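\documentclass[a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\bar\kappa}
\newcommand{\sloc}{\mathrm{sloc}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Spectral multipliers on Heisenberg type groups]
{The range of $p$ in the sharp $p$-specific multiplier theorem on Heisenberg type groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
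Let $L$ be the sub-Laplacian on a Heisenberg type group of dimension $d$ whose first layer has dimension $d_1$. We prove that the sharp regularity condition $s>d\,|1/p-1/2|$ gives $L^p$-bounded spectral multipliers if $|1/p-1/2|\ge 1/\lfloor 4(d_1+1)/3\rfloor$, and that it does not if $0<|1/p-1/2|<1/(2d_1)$. The Euclidean form of the Bochner--Riesz conjecture turns out to be false on every Heisenberg type group. On the three-dimensional Heisenberg group the exact range is $p\le 4/3$, together with its dual.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}

Let $G$ be a Heisenberg type group. Thus $G=\R^{d_1}\times\R^{d_2}$ with the product
\[
(x,u)(y,v)=(x+y,u+v+\tfrac12[x,y]),\qquad \mu\cdot[x,y]=\langle J_\mu x,y\rangle,
\]
where the skew-symmetric matrices $J_\mu$ are linear in $\mu\in\R^{d_2}$ and satisfy $J_\mu^2=-|\mu|^2I$. Then $d_1$ is even and $d_2<d_1$. We put $d=d_1+d_2$. The Heisenberg group $\mathbb H_n$ is the case $d_1=2n$, $d_2=1$. The sub-Laplacian is
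\[
L=-(X_1^2+\dots+X_{d_1}^2),\qquad X_j=\partial_{x_j}+\tfrac12[x,e_j]\cdot\nabla_u .
\]
The regularity of a multiplier is measured by $\|F\|_{L^2_{s,\sloc}}=\sup_{t>0}\|\eta F(t\,\cdot)\|_{L^2_s}$, where $0\ne\eta\in C_c^\infty(0,\infty)$ is fixed.

Christ \cite{Ch91} and Mauceri and Meda \cite{MM90} showed that finiteness of this norm for some $s>(d_1+2d_2)/2$ makes $F(L)$ bounded on $L^p$ for $1<p<\infty$. Müller and Stein \cite{MS94} and Hebisch \cite{He93} lowered the threshold to $d/2$. For an individual exponent $1\le p<2$, write
\[
\frac1q=\frac1p-\frac12 .
\]
By \cite{MMN23}, one cannot do with less than $d/q$ derivatives. The question is for which $q$ the condition $s>d/q$ is sufficient.

Niedorf \cite{Ni24} proved sufficiency for $q\le d_2+1$; see \cite{Ni25,Si26} for Métivier groups. On $\mathbb H_n$ this covers only $p=1$. Müller, Niedorf, Seeger and Stovall \cite{MNSS26} recently obtained the range $q\le 2(d_1+2)/3$ on $\mathbb H_n$. They expect the same range on all Heisenberg type groups, and they ask for larger ones. The Euclidean Bochner--Riesz and square function conjectures suggest that the final answer should be $q\le 2d$.

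Our first result enlarges the known range on every Heisenberg type group. Let
\[
q_*=\Big\lfloor\frac{4(d_1+1)}3\Big\rfloor,\qquad p_*=\frac{2q_*}{q_*+2}.
\]

\begin{theorem}\label{thm:main}
Let $G$ be a Heisenberg type group and $1\le p\le p_*$.
\begin{enumerate}
\item If $p>1$ and $s>d(1/p-1/2)$, then every bounded Borel function $F$ satisfies
\[
\|F(L)\|_{p\to p}\le C_{p,s}\|F\|_{L^2_{s,\sloc}}.
\]
\item If $\delta>d(1/p-1/2)-1/2$, then $\sup_{t>0}\|(1-tL)_+^\delta\|_{p\to p}<\infty$.
\end{enumerate}
\end{theorem}

Note that $q_*\ge d_1+2$. In particular, on $\mathbb H_n$ the theorem contains the whole Stein--Tomas range $p\le 2(d+1)/(d+3)$. Our second result shows that the Euclidean prediction is wrong.

\begin{theorem}\label{thm:lower}
Let $G$ be a Heisenberg type group, $1\le p<2$ and $s,\delta\ge0$. If the inequality in Theorem~\ref{thm:main}(1) holds for all $F$, then
\[
s\ge\frac{d_1+3d_2}{3q}+\frac13 .
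\]
If $(1-L)_+^\delta$ is bounded on $L^p(G)$, then
\[
\delta\ge\frac{d_1+3d_2}{3q}-\frac16 .
\]
\end{theorem}

These bounds exceed $d/q$ and $d/q-1/2$ exactly when $q>2d_1$, that is, when $p>2d_1/(d_1+1)$. For $2d_1<q<2(d_1+3d_2)$ the second one also exceeds the Bochner--Riesz index $\max\{d/q-1/2,0\}$. If $d_1=2$, then $q_*=2d_1$ and the two theorems meet.

\begin{corollary}
Let $G=\mathbb H_1$ and $1<p<2$. Each of the two statements of Theorem~\ref{thm:main} holds if and only if $p\le 4/3$.
\end{corollary}

The table lists the largest admissible $p$ in some examples.
\[
\begin{array}{c|c|c|c}
(d_1,d_2)&\text{\cite{Ni24,MNSS26}}&\text{Theorem~\ref{thm:main}}&\text{limit set by Theorem~\ref{thm:lower}}\\\hline
(2,1)&8/7&4/3&4/3\\
(4,1),\ (4,3)&4/3&3/2&8/5\\
(8,7)&8/5&12/7&16/9
\end{array}
\]
For $d_1\ge4$ we do not settle the interval $q_*<q\le 2d_1$. Nor do we determine the optimal regularity for $q>2d_1$.

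\subsection{Structure of the proof}

Following \cite{Ni24}, we cut the multiplier into pieces with Fourier support in $[-R,R]$, and cut these according to the size of the central frequency. After a dilation, a piece describes waves of frequency $\lambda$ that run for time $T=R/\lambda$ along helices of unit radius. As in \cite{MNSS26}, we pass to a square function. The obstacle, pointed out there, is that only $d_1-1$ principal curvatures are nonzero: the characteristic surfaces are cylinders with $d_2$ flat directions. Our proof rests on two observations.

First, we run the iteration of Bourgain and Guth \cite{BG11}, in the version that uses decoupling \cite{BD15,Gu18}, with caps of the same size $\sigma$ in the curved and the flat directions. Decoupling the flat directions trivially costs $\sigma^{-2d_2/q}$. This is exactly what is gained by rescaling in $d$ rather than $d_1$ variables. We are left with the Bourgain--Guth exponent of $\R^{d_1}$, which is $q_*$. For the Euclidean square function, a vector-valued iteration of this kind is due to Lee \cite{Le18}.

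Second, no parametrix for long times is needed. The iteration takes place at unit time and ends with $L^2$ norms over tubes in phase space. Wave packets, which are not disturbed by caustics, carry such a tube back to a set of volume $\sigma^{d-1}T^{d_2}$. There we apply Hölder's inequality, in the spirit of Fefferman \cite{Fe73}.

Theorem~\ref{thm:lower} comes from a Knapp type example. Geodesics with nearly the same initial direction but different curvatures stay together in a box with sides $\sigma$, $\sigma^2$, $\sigma^3$.

\subsection{Structure of the paper}

Section~\ref{sec:schr} treats the Schrödinger group. The two observations above are made precise in Sections~\ref{sec:osc} and~\ref{sec:tubes}. In Section~\ref{sec:red} we reduce Theorem~\ref{thm:main} to a dyadic estimate, which is proved in Section~\ref{sec:proof}. Section~\ref{sec:counter} contains the proof of Theorem~\ref{thm:lower}.

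\subsection{Notation}

We write $x=(x_1,x')$, $D=-i\nabla_x$, $\U=-i\nabla_u$, $\langle t\rangle=1+|t|$ and $\hat f(\xi)=\int f(x)e^{-ix\xi}dx$. The constant $c>0$ is small and depends only on $G$. Implicit constants may depend on $c$, except in expressions such as $O(c^{1/2})$.

From Lemma~\ref{lem:packet} to the end of Section~\ref{sec:tubes}, $1/\eps$ is a large integer, $\lambda$ is a large power of $2$, and $1\le T\le\lambda^{1/\eps}$. Implicit constants may depend on $\eps$, but exponents denoted by $C$ do not. We write $A\lessapprox B$ for $A\lesssim\lambda^{C\eps}B$. A term is \emph{negligible} if, for every $M$, it is $O(\lambda^{-M})$ times the $L^2$ norm of the input.

\section{The Schrödinger group on Heisenberg type groups}\label{sec:schr}

Let $f^\mu(x)=\int f(x,u)e^{-i\mu\cdot u}du$. Then $(Lf)^\mu=L^\mu f^\mu$, where $L^\mu=|D+\frac12J_\mu x|^2$ has the eigenvalues $(2j+d_1/2)|\mu|$, $j\ge0$; see \cite[Section~2]{Ni24}. For $0<t|\mu|<\pi$, the integral kernel of $e^{-itL^\mu}$ is given by Mehler's formula (cf.\ \cite{MS15})
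\begin{equation}\label{eq:mehler}
\Big(\frac{|\mu|}{4\pi i\sin t|\mu|}\Big)^{d_1/2}\exp\Big(\frac i4|\mu|\cot(t|\mu|)\,|x-y|^2+\frac i2\langle J_\mu x,y\rangle\Big).
\end{equation}
Fix a smooth $\chi\ge0$ with integral $1$ and support in $[\frac12-c,\frac12+c]$. Then $|\hat\chi|\ge1/2$ on $[-3,3]$. For $\kappa\ge1$, put
\[
\Pi_\kappa=\hat\chi(L/\kappa-\kappa)=\int\chi(t)e^{it\kappa}e^{-itL/\kappa}\,dt,
\]
and let
\[
\varphi(x,y,\nu)=\tfrac12\langle J_\nu x,y\rangle+\int_0^{|x-y|}\sqrt{1-|\nu|^2\rho^2/4}\,d\rho .
\]

\begin{lemma}\label{lem:kernel}
For $|\nu|\le c$, the operator $\Pi_\kappa$ acts on $f^{\kappa\nu}$ by the kernel
\[
\kappa^{(d_1-1)/2}e^{i\kappa\varphi(x,y,\nu)}a_\kappa(x-y,\nu)+O_M\big(\kappa^{-M}\langle x-y\rangle^{-M}\big).
\]
The functions $a_\kappa$ are bounded in $C^\infty$ and vanish unless $||x-y|-1|\le3c$. The corresponding kernel of $\Pi_\kappa^2$ is of the size of the error term unless $||x-y|-2|\le6c$.
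\end{lemma}

\begin{proof}
Put $\rho=|x-y|$ and insert \eqref{eq:mehler}. The phase in $t$ is $\kappa$ times $t+\frac14|\nu|\cot(t|\nu|)\rho^2$. Its critical point is nondegenerate and is given by $\rho=2\sin(t|\nu|)/|\nu|$. The critical value vanishes at $\rho=0$ and has the $\rho$-derivative $\cos t|\nu|=(1-|\nu|^2\rho^2/4)^{1/2}$. Apply stationary phase, and integrate by parts for the remaining $\rho$. For $\Pi_\kappa^2$, replace $\chi$ by $\chi*\chi$.
\end{proof}

Since $J_\nu(x-y)$ is orthogonal to $x-y$ and has length $|\nu||x-y|$, we have the eikonal equation
\begin{equation}\label{eq:eikonal}
|\nabla_x\varphi+\tfrac12J_\nu x|=1 .
\end{equation}

We turn to long times. Points of phase space are written $\gamma=(x,u,\xi,\nu)$. Let $\eta=\xi+\frac12J_\nu x$ and $H=|\eta|^2$. The Hamiltonian flow $\gamma(t)$ of $H$ is given by
\[
\dot x=2\eta,\qquad\dot\eta=2J_\nu\eta,\qquad\dot u=\partial_\nu H=[x,\eta],\qquad\dot\nu=0 .
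\]
For $\nu\neq0$ and $\vartheta=2|\nu|t$, the identity $[J_\nu^{-1}\eta,\eta]=|\eta|^2\nu/|\nu|^2$ gives
\begin{equation}\label{eq:flow}
\begin{aligned}
x(t)&=x_0+J_\nu^{-1}\big(\cos\vartheta-1+|\nu|^{-1}\sin\vartheta\,J_\nu\big)\eta_0,\\
u(t)&=u_0+\tfrac12[x_0-J_\nu^{-1}\eta_0,\,x(t)-x_0]+\vartheta\,|\eta_0|^2\nu/(2|\nu|^3).
\end{aligned}
\end{equation}
For fixed $\nu$, the flow acts on $\zeta=(x,\xi)$ by a linear symplectic map $S_\nu(t)$.

Let $V(t)=e^{-itL/\lambda}$. It acts on $f^{\lambda\nu}$ by $V_\nu(t)=\exp(-it\lambda H(x,D/\lambda,\nu))$. Since $H$ is quadratic in $\zeta$, Egorov's theorem is exact \cite[Chapter~4]{Fo89}: the Weyl quantization of a symbol $a(x,D/\lambda)$ satisfies $V_\nu(-t)\,a\,V_\nu(t)=a\circ S_\nu(t)$. In particular,
\begin{equation}\label{eq:egorov}
V_\nu(t)W(\zeta)=W(S_\nu(t)\zeta)V_\nu(t),\qquad W(x_0,\xi_0)g(x)=e^{i\lambda\xi_0\cdot(x-x_0/2)}g(x-x_0).
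\end{equation}
We call $\nu$ \emph{$T$-admissible} if $|\nu|\le c$ and either $T=1$ or $|\nu|\ge c^2$.

\begin{lemma}\label{lem:bounds}
Let $\lambda\gtrsim1$ and $T\ge1$, let $\nu$ be $T$-admissible, and put $\|g\|_{(M)}=\sum_{|\alpha|+|\beta|\le M}\|x^\alpha(D/\lambda)^\beta g\|_2$. Then
\begin{align*}
|\partial_\nu^\alpha S_\nu(t)|&\lesssim T^{|\alpha|}\langle t/T\rangle^{|\alpha|+1},\\
\|\partial_\nu^\alpha V_\nu(t)g\|_{(M)}&\lesssim(\lambda T)^{|\alpha|}\langle t/T\rangle^{C(M+|\alpha|)}\|g\|_{(M+2|\alpha|)} .
\end{align*}
\end{lemma}

\begin{proof}
We have $\eta(t)=e^{2tJ_\nu}\eta_0$. The first bound follows by integrating this if $T=1$, and from \eqref{eq:flow} otherwise. For $\alpha=0$, the second bound follows from the first by Egorov's theorem. Duhamel's formula gives $\partial_\nu V_\nu(t)=-i\lambda V_\nu(t)B_\nu(t)$, where $B_\nu(t)$ quantizes the quadratic form $\int_0^t\partial_\nu H\circ S_\nu(t')\,dt'$. The coefficients of $\partial_\nu^\alpha B_\nu(t)$ are $O(T^{|\alpha|+1}\langle t/T\rangle^{|\alpha|+3})$. Differentiate repeatedly.
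\end{proof}

A \emph{packet at} $\gamma=(x_0,u_0,\xi_0,\nu_0)$ is a function $\Psi$ on $G$ with
\[
\Psi^{\lambda\nu}=e^{-i\lambda\nu\cdot u_0}\,W(x_0,\xi_0)\big[b\big(\lambda^{1/2}\,\cdot\,,\lambda^{1/2}T(\nu-\nu_0)\big)\big],
\]
where the \emph{profile} $b(X,Y)$ is supported in $|Y|\lesssim1$ and satisfies $|X^\alpha\partial^\beta b|\lesssim\lambda^{C\eps(1+|\alpha|+|\beta|)}$. A packet is negligible, and rapidly decreasing, outside a set $|x-x_0|\lessapprox\lambda^{-1/2}$, $|u-u_0|\lessapprox T\lambda^{-1/2}$.

\begin{lemma}\label{lem:packet}
Let $\Psi$ be a packet at $\gamma$. Suppose that $|x_0|+|\xi_0|\lesssim1$ and that all $\nu$ with $|\nu-\nu_0|\lesssim\lambda^{-1/2}$ are $T$-admissible. If $|t|\lessapprox T$, then $V(t)\Psi$ is a packet at $\gamma(t)$.
\end{lemma}

\begin{proof}
In the variable $X=\lambda^{1/2}x$, the operator $V_\nu(t)$ becomes the same operator with $\lambda=1$. By Lemma~\ref{lem:bounds} with $\lambda=1$, it maps profiles to profiles. By \eqref{eq:egorov}, it remains to consider $W(S_\nu(t)\zeta_0)$, where $\zeta_0=(x_0,\xi_0)$.

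Put $\zeta=S_{\nu_0}(t)\zeta_0$ and $\Delta=S_\nu(t)\zeta_0-\zeta$, and let $\varpi(\zeta,\Delta)=\xi\cdot\Delta_x-x\cdot\Delta_\xi$. Then
\[
W(\zeta+\Delta)=e^{-i\lambda\varpi(\zeta,\Delta)/2}\,W(\zeta)W(\Delta).
\]
As a function of $Y=\lambda^{1/2}T(\nu-\nu_0)$, the vector $\lambda^{1/2}\Delta$ has derivatives of order $j$ of size $O(\lambda^{C\eps(1+j)})$, by Lemma~\ref{lem:bounds}. Hence $W(\Delta)$ preserves profiles. Next, differentiate Hamilton's equations in $\nu$. Since $\partial_\nu H$ is homogeneous of degree two in $\zeta$, this gives
\[
\frac d{dt}\,\tfrac12\varpi(\zeta,\partial_\nu\zeta)=\tfrac12\,\zeta\cdot\nabla_\zeta\partial_\nu H=\partial_\nu H=\dot u .
\]
Therefore $\frac\lambda2\varpi(\zeta,\Delta)=\lambda(\nu-\nu_0)\cdot(u(t)-u_0)+\mathcal R$. The second order Taylor remainder $\mathcal R$ obeys the same bounds as $\lambda^{1/2}\Delta$, so $e^{-i\mathcal R}$ can be absorbed into the profile.
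\end{proof}

\section{An oscillatory integral estimate with flat directions}\label{sec:osc}

In Sections~\ref{sec:osc}, \ref{sec:tubes} and~\ref{sec:proof} we take $q=q_*$, $r=p_*'$ and $k=\lceil q/2\rceil$. Then $1/r=1/2-1/q$, and
\begin{equation}\label{eq:exponents}
2\le k\le d_1,\qquad\frac{2k}{k-1}\le r\le\frac{2k}{k-2},\qquad q\le2d_1+2-k .
\end{equation}
The index $\kappa$ runs over the integers in $[\lambda/10,10\lambda]$, and $\bk=\kappa/\lambda$. For vectors indexed by $\kappa$, $|\cdot|$ is the $\ell^2$ norm.

Fix $a=O(c^{1/2})$. For $\x=(x,u)$ and $\omega=(y',\nu)\in\R^{d_1-1}\times\R^{d_2}$, put
\[
\phi(\x,\omega)=\nu\cdot u+\varphi(x,(a,y'),\nu),\qquad
\T g(\x)=\Big(\int e^{i\kappa\phi(\x,\omega)}g_\kappa(\omega)\,d\omega\Big)_\kappa,
\]
where the $g_\kappa$ are supported in $|\omega|=O(c^{1/2})$. Let $\Omega=\{|x-e_1|\le c,\ |u|\le\lambda^{C/\eps}\}$.

A \emph{$\sigma$-cap} $\tau$ consists of a center $\omega_\tau=(y'_\tau,\nu_\tau)$ and a function $\chi_\tau$ supported in $|\omega-\omega_\tau|\lesssim\sigma$ with $|\partial^\alpha\chi_\tau|\lesssim\sigma^{-|\alpha|}$. For $v=(v',v'')\in\sigma\Z^{d-1}$, define
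\[
\|g\|_{\tau,v}^2=\sum_\kappa\kappa^{d-1}\int_{|w-v|\lesssim\sigma}\big|\widehat{\chi_\tau g_\kappa}(-\kappa w)\big|^2\,dw .
\]

\begin{proposition}\label{prop:osc}
There are $O(1)$ scales $\sigma\in[\lambda^{-1/2},1]$, each with a boundedly overlapping family of $\sigma$-caps $\tau$, such that, up to a negligible error,
\[
\|\T g\|_{L^r(\Omega)}\lessapprox\lambda^{-d/r}\max_\sigma\,\sigma^{-(d-1)/q}\Big(\sum_{\tau,v}\|g\|_{\tau,v}^r\Big)^{1/r}.
\]
Only those $v$ with $|v'|=O(c^{1/2})$ and $|v''|\le\lambda^{C/\eps}$ occur.
\end{proposition}

\subsection{Rescaling}

Let $K\sim\lambda^{\eps^2}$ be a power of $2$, and let $N=K^{1/\eps}\sim\lambda^\eps$. Consider a $\sigma$-cap $\tau$ with $\sigma\le1/N$ and $\Lambda:=\lambda\sigma^2\ge N^4$.

The matrix $\partial_{x'}\partial_{y'}\phi$ is close to $-I$, and $\partial_\omega\phi-(0,u)$ does not depend on $u$. So $\x\mapsto(x_1,\partial_\omega\phi(\x,\omega_\tau))$ is a change of variables near $\Omega$, with uniform bounds. We set
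\[
P=(t,Z)=\big(\lambda\sigma^2x_1,\ \lambda\sigma\,\partial_\omega\phi(\x,\omega_\tau)\big),\qquad
\Phi(P,\omega)=\lambda\big(\phi(\x,\omega_\tau+\sigma\omega)-\phi(\x,\omega_\tau)\big),
\]
and $\E f(P)=(\int e^{i\bk\Phi(P,\omega)}f_\kappa(\omega)\,d\omega)_\kappa$. If $f(\omega)=(\chi_\tau g)(\omega_\tau+\sigma\omega)$, then
\begin{equation}\label{eq:rescale}
|\T(\chi_\tau g)(\x)|=\sigma^{d-1}|\E f(P)|,\qquad d\x\sim\lambda^{-d}\sigma^{-d-1}\,dP .
\end{equation}
By Taylor's formula,
\begin{equation}\label{eq:Phi}
\Phi(P,\omega)=Z\cdot\omega+\Lambda\,h(t/\Lambda,\sigma Z/\Lambda,\omega),
\end{equation}
where $h$ is bounded in $C^\infty$ and $h=\frac12\phi_{\omega\omega}(\x,\omega_\tau)\,\omega\cdot\omega+O(\sigma)$.

To compute the curvature, write $z=(x',u)$. Equation \eqref{eq:eikonal} says that $\partial_{x_1}\phi=\mathsf q(x,\partial_z\phi)$, where
\[
\mathsf q(x,\xi',\nu)=\sqrt{1-|\eta'|^2}-\tfrac12(J_\nu x)_1,\qquad\eta'=\xi'+\tfrac12(J_\nu x)' .
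\]
Differentiating once in $\omega$ shows that $\mathcal Y=\partial_{x_1}-\nabla_{\xi',\nu}\mathsf q\cdot\partial_z$ annihilates $\partial_\omega\phi$. Thus $\mathcal Y$ is the derivative along the first of the new coordinates. Differentiating twice gives $\mathcal Y\phi_{\omega\omega}=\phi_{z\omega}^\top(\nabla^2_{\xi',\nu}\mathsf q)\,\phi_{z\omega}$. Now $\eta'$ is linear in $(\xi',\nu)$, and the Hessian of $\sqrt{1-|\eta'|^2}$ is close to $-I$. Hence $\mathcal Y\phi_{\omega\omega}=-A^\top A$, where $A$ is a smooth $(d_1-1)\times(d-1)$ matrix whose left square block is uniformly invertible.

Let $\Q$ be a cube of side $\Lambda/N$ in the variable $P$, and evaluate $A$ at its center. By \eqref{eq:Phi} and $\sigma\le1/N$,
\begin{equation}\label{eq:model}
\nabla_P\Phi(P,\omega)=\big(-\tfrac12|A\omega|^2,\ \omega\big)+O(1/N)\qquad\text{for }P\in2\Q,\ |\omega|\lesssim1,
\end{equation}
and this may be differentiated in $\omega$. Below, $B$ denotes a dyadic cube of side $K^3$.

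\subsection{The multilinear estimate}

The next lemma is a vector-valued form of the multilinear restriction theorem \cite{BCT06}, cf.\ \cite{Le18}. The proof adapts the short arguments of Guth \cite{Gu15} and Bejenaru \cite{Be17}.

\begin{lemma}\label{lem:multi}
Let $|\omega_j|\lesssim1$, $1\le j\le k$, and suppose that the vectors $\mathbf e_j=(1,A^\top A\omega_j)$ satisfy $|\mathbf e_1\wedge\dots\wedge\mathbf e_k|\gtrsim K^{-k}$. If $f_j$ is supported in $|\omega-\omega_j|\lesssim1/N$, then
\[
\sum_{B\subset\Q}\prod_{j=1}^k\sup_{2B}|\E f_j|^{r/k}\lessapprox\prod_{j=1}^k\|f_j\|_2^{r/k}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal C(\rho,b)$ be the best constant in this inequality when $\Q$ is replaced by a dyadic subcube of side $\rho$ and the supports have radius $b/N$. Since $|\E f|\lesssim\|f\|_2$, we have $\mathcal C(N^2,b)\lesssim_bN^{2d}$. We claim that
\begin{equation}\label{eq:step}
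\mathcal C(N\rho,b)\lesssim_bK^C\,\mathcal C(\rho,2b)+1\qquad\text{for }\rho\ge N^2 .
\end{equation}
The lemma follows after $O(1/\eps)$ applications, because $K^{1/\eps}=N$.

Take a subcube of side $N\rho$ with center $P_0$, and let
\[
F_{j,\kappa}(w)=\int e^{i\bk(\Phi(P_0,\omega)+w\cdot\omega)}f_{j,\kappa}(\omega)\,d\omega .
\]
Then $\|F_j\|_2\sim\|f_j\|_2$. Let $\varrho_j$ be a bump function that equals $1$ on the support of $f_j$ and is supported in the doubled ball. By Fourier inversion,
\[
(\E f_j(P))_\kappa=\Big(\frac\bk{2\pi}\Big)^{d-1}\int F_{j,\kappa}(w)\int e^{i\bk(\Phi(P,\omega)-\Phi(P_0,\omega)-w\cdot\omega)}\varrho_j(\omega)\,d\omega\,dw .
\]
Put $\pi_j(t,Z)=Z-tA^\top A\omega_j$, so that $\pi_j\mathbf e_j=0$. By \eqref{eq:model}, the $\omega$-gradient of the inner phase is $\bk(\pi_j(P-P_0)-w)+O(\rho)$, and its higher derivatives are $O(N\rho)$. Where $|w-\pi_j(P-P_0)|\gg\rho$, each integration by parts gains a factor $N/|w-\pi_j(P-P_0)|\le1/N$.

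Consequently, near a subcube $\Q'$ of side $\rho$ with center $P'$, we may restrict the $w$-integral to $|w-\pi_j(P'-P_0)|\lesssim\rho$, with a negligible error. The result is $\E f_{j,\Q'}$, where $f_{j,\Q'}$ is supported in $\supp\varrho_j$ and
\[
\|f_{j,\Q'}\|_2^2\lesssim\int_{|w-\pi_j(P'-P_0)|\lesssim\rho}|F_j(w)|^2\,dw .
\]
Apply the discrete Loomis--Whitney inequality on the translates of the span of the $\mathbf e_j$, and sum over the translates. Since $r/(2k)\ge1/(k-1)$, this gives
\[
\sum_{\Q'}\prod_j\|f_{j,\Q'}\|_2^{r/k}\lesssim K^C\prod_j\|f_j\|_2^{r/k},
\]
and \eqref{eq:step} follows.
\end{proof}

\subsection{Decoupling}

We use the following theorem of Bourgain and Demeter \cite[Theorem~1.2]{BD15}. Let $k\ge3$ and $2\le r\le2k/(k-2)$. Suppose that the functions $U_\theta$ have Fourier supports in the $K^{-2}$-neighborhoods of boundedly overlapping sectors of aperture $1/K$ of the truncated light cone in $\R^k$. Then $\|\sum U_\theta\|_r\lesssim K^\eps(\sum\|U_\theta\|_r^2)^{1/2}$. By Hölder's inequality,
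\begin{equation}\label{eq:BD}
\Big\|\sum U_\theta\Big\|_r\lesssim K^{(k-2)/q+\eps}\Big(\sum\|U_\theta\|_r^r\Big)^{1/r}.
\end{equation}
This form extends to cylinders over the cone by Fubini's theorem, and to $\ell^2$-valued functions by Gaussian randomization.

\begin{lemma}\label{lem:dec}
Let $\omega_\theta$ be distinct points of $K^{-1}\Z^{d-1}$ with $|\omega_\theta|\lesssim1$. Suppose that all $A\omega_\theta$ lie within $O(1/K)$ of an affine $(k-2)$-plane. Suppose that $u_\theta=(u_{\theta,\kappa})_\kappa$, where $\hat u_{\theta,\kappa}$ is supported within $O(K^{-2})$ of $\{\bk(-\frac12|A\omega|^2,\omega):|\omega-\omega_\theta|\lesssim1/K\}$. Then
\[
\Big\|\sum u_\theta\Big\|_r\lesssim K^{(k-2+2d_2)/q+\eps}\Big(\sum\|u_\theta\|_r^r\Big)^{1/r}.
\]
\end{lemma}

\begin{proof}
Choose a Schwartz function $\varrho\neq0$ on $\R$ with $\hat\varrho$ compactly supported, and put
\[
U_\theta(P,w)=\varrho(K^{-2}w)\big(e^{i\bk w}u_{\theta,\kappa}(P)\big)_\kappa .
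\]
It suffices to prove the inequality for the $U_\theta$. Their Fourier supports lie within $O(K^{-2})$ of the conic sets $\{\bk(-\frac12|A\omega|^2,\omega,1)\}$, where now $\bk\in[1/10,10]$ is arbitrary.

Group the $\theta$ according to the $\nu$-component of $\omega_\theta$. There are $O(K^{d_2})$ groups. They are picked out by boundedly overlapping multipliers in the last $d_2+1$ frequency variables, with uniformly integrable kernels. Interpolating between $L^2$ and $L^\infty$, we can separate the groups at the cost $K^{d_2(1-2/r)}=K^{2d_2/q}$.

Within one group, the points $A\omega_\theta$ are separated by $\gtrsim1/K$. For $k=2$ there are $O(1)$ of them and we are done. For $k\ge3$, use $\eta=A\omega$ and $\nu$ as frequency variables. Translations and rotations in $\eta$ are induced by linear maps preserving the cone $\{\bk(-\frac12|\eta|^2,\eta,1)\}$. So we may assume that $\eta=(\eta_a,\eta_b)$ with $\eta_a\in\R^{k-2}$ and $|\eta_b|\lesssim1/K$. Then $|\eta|^2=|\eta_a|^2+O(K^{-2})$. The supports therefore lie in a cylinder over the $O(K^{-2})$-neighborhood of a linear image of the light cone in $\R^k$, and \eqref{eq:BD} applies.
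\end{proof}

\subsection{Proof of Proposition \ref{prop:osc}}

Start with a smooth partition of unity into $1/N$-caps. Subdivide each $\sigma$-cap into $\sigma/K$-caps by multiplying $\chi_\tau$ with a smooth partition of unity centered on a lattice. Stop at the last scale with $\lambda\sigma^2\ge N^4$. There are $O(\eps^{-2})$ generations, so the bounds in the definition of a cap, and the bounded overlap, persist.

Fix a $\sigma$-cap $\tau$ and let $f$ be as in \eqref{eq:rescale}. Let $f=\sum f_\theta$ be the decomposition given by the children of $\tau$. It is centered at points $\omega_\theta\in K^{-1}\Z^{d-1}$. Define $f_v$ by restricting $\hat f_\kappa(-\bk w)$ to $|w-\lambda\sigma v|\lesssim\Lambda$. Then
\begin{equation}\label{eq:fv}
\|f_v\|_2\sim\sigma^{-(d-1)/2}\|g\|_{\tau,v}.
\end{equation}
By \eqref{eq:Phi}, $\partial_\omega\Phi=Z+O(\Lambda)$. Let $\varrho$ be a bump function at a scale between $1/N$ and $1$. Integration by parts shows that $\E(\varrho f)-\E(\varrho f_v)$ is negligible on the \emph{tube} $|Z-\lambda\sigma v|\lesssim\Lambda$. The tubes that meet the image of $\Omega$ have $v$ in the stated range. At the last scale their volume is $\lessapprox1$, so there
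\begin{equation}\label{eq:last}
\|\E f\|_r\lessapprox\Big(\sum_v\|f_v\|_2^r\Big)^{1/r}.
\end{equation}
Here and below, negligible errors are omitted and norms are taken over the image of $\Omega$. At all other scales we claim that
\begin{equation}\label{eq:one}
\|\E f\|_r\lesssim K^{(k-2+2d_2)/q+\eps}\Big(\sum_\theta\|\E f_\theta\|_r^r\Big)^{1/r}+N^C\Big(\sum_v\|f_v\|_2^r\Big)^{1/r}.
\end{equation}
On the right, the domain is enlarged by $O(K^3)$. In the original variables this is $O(N^{-3})$, which is harmless.

To prove \eqref{eq:one}, fix $B\subset\Q$ and put $a_\theta=\|\E f_\theta\|_{L^r(2B)}$. Call $\theta$ \emph{significant} if $a_\theta\ge K^{-d}\max a_{\theta'}$. The other $\theta$ together contribute $O(\max a_{\theta'})$ to $\|\E f\|_{L^r(B)}$. Split each significant $f_\theta$ smoothly into pieces supported at scale $1/N$. Select the piece $\varrho_\theta f$ for which $\sup_{2B}|\E(\varrho_\theta f)|$ is largest, and call its center $\omega_\theta^*$.

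Suppose first that all these points $A\omega_\theta^*$ lie within $1/K$ of an affine $(k-2)$-plane. Let $\varrho_B$ be a bump function supported in $2B$ and equal to $1$ on $B$. By \eqref{eq:model} and integration by parts in $P$, the function $\varrho_B\E f_\theta$ has the Fourier support required in Lemma~\ref{lem:dec}, up to a negligible error. Hence
\[
\|\E f\|_{L^r(B)}\lesssim K^{(k-2+2d_2)/q+\eps}\Big(\sum a_\theta^r\Big)^{1/r}.
\]
Summing over such $B$ gives the first term in \eqref{eq:one}.

Otherwise we can choose significant $\theta_1,\dots,\theta_k$ one after another, so that each $A\omega^*_{\theta_j}$ has distance at least $1/K$ from the affine span of its predecessors. Since $A^\top$ is uniformly injective, the points $\omega^*_{\theta_j}$ satisfy the hypothesis of Lemma~\ref{lem:multi}. Moreover,
\[
\|\E f\|_{L^r(B)}\lesssim N^C\prod_j\sup_{2B}|\E(\varrho_{\theta_j}f)|^{1/k}.
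\]
On a tube, we may replace $f$ by $f_v$ on the right. A tube is covered by $O(N^d)$ cubes $\Q$, and there are $O(N^C)$ possible $k$-tuples of pieces. So Lemma~\ref{lem:multi} gives the second term in \eqref{eq:one}.

Now split $\T g$ into $1/N$-caps by the triangle inequality, iterate \eqref{eq:one}, and finish with \eqref{eq:last}. By \eqref{eq:rescale} and \eqref{eq:fv}, the scale $\sigma$ contributes
\[
\lessapprox\lambda^{-d/r}\,\sigma^{-(k-2+2d_2)/q}\,\sigma^{(d+1)/q-1}\Big(\sum_{\tau,v}\|g\|_{\tau,v}^r\Big)^{1/r}.
\]
The exponent of $\sigma$ equals $(2d_1+2-k)/q-1-(d-1)/q$. By \eqref{eq:exponents}, it is at least $-(d-1)/q$. \qed

\section{Estimates on tubes in phase space}\label{sec:tubes}

Fix a smooth $\beta_0$ on $\R^{d_2}$, supported in $|\nu|\le c/20$ and equal to $1$ for $|\nu|\le c/40$. Put $\beta_1=\beta_0-\beta_0(2\,\cdot)$. We assume that
\begin{equation}\label{eq:data}
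|t_0|\le T,\qquad\text{and either }\beta=\beta_1,\text{ or }\beta=\beta_0\text{ and }T=1 .
\end{equation}
Let $m_\kappa$ be supported in $[\kappa-1,\kappa+1]$, and let $b_\kappa(y',\nu)$ be supported in $|y'|=O(c^{1/2})$, $|\nu|\le c$. Both families are assumed to be bounded in $C^\infty$. Let $\chi_0(x)$ be real, smooth and supported in $|x+e_1|\le10c$. Define
\begin{equation}\label{eq:g}
\begin{gathered}
f_\kappa=e^{it_0\sqrt L}\,m_\kappa(\sqrt L)\,\beta(\U/\lambda)f,\qquad g_\kappa=\mathcal A_\kappa(\chi_0f_\kappa),\\
\mathcal A_\kappa w(y',\nu)=\lambda^{d_2/2}\,b_\kappa(y',\nu)\,(\Pi_\kappa w)^{\kappa\nu}(a,y').
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:tubes}
Let $f$ be supported in the Euclidean ball of radius $\lambda^{C/\eps}$ about the origin. Then $\|g\|_2\lesssim\|f\|_2$, and for $\sigma,\tau,v$ as in Proposition~\ref{prop:osc},
\[
\Big(\sum_{\tau,v}\|g\|_{\tau,v}^r\Big)^{1/r}\lessapprox(\sigma^{d-1}T^{d_2})^{1/q}\|f\|_r .
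\]
\end{proposition}

\begin{proof}
(1) \emph{The $L^2$ bound.} Let $w$ be supported in $|x+e_1|\le20c$. We apply Lemma~\ref{lem:kernel} with $x_1$ and $\nu$ frozen. The mixed Hessian of $\varphi((a,y'),x,\nu)$ in $(y',x')$ is close to $-I$. So Hörmander's $L^2$ theorem \cite[Chapter~IX, 1.1]{St93} gains the factor $\kappa^{-(d_1-1)/2}$. Integrating in $x_1$ and using Plancherel's theorem in $u$, we get $\|\mathcal A_\kappa w\|_2\lesssim\|w\|_2$. Since the $m_\kappa$ have bounded overlap,
\begin{equation}\label{eq:L2}
\sum_{\tau,v}\|g\|_{\tau,v}^2\lesssim\|g\|_2^2\lesssim\sum_\kappa\|f_\kappa\|_2^2\lesssim\|f\|_2^2 .
\end{equation}

Now fix $\tau$ and $v$. We shall find a set $\mathcal R\subset G$ of volume $\lessapprox\sigma^{d-1}T^{d_2}$ such that $\|g\|_{\tau,v}$ is negligible whenever $f$ vanishes on $\mathcal R$. Splitting $f$ and using \eqref{eq:L2} for $f\mathbf 1_{\mathcal R}$ then gives
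\[
\|g\|_{\tau,v}\lessapprox(\sigma^{d-1}T^{d_2})^{1/2}\|f\|_\infty .
\]
The proposition follows by interpolating this with \eqref{eq:L2}.

\smallskip
(2) \emph{Decomposition into packets.} Choose a real $b\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}b(\cdot-j)^2=1$. Let $\Psi_\gamma$ be the packet with profile $b$ at
\[
\gamma=(x_0,u_0,\xi_0,\nu_0)\in\lambda^{-1/2}\big(\Z^{d_1}\times T\Z^{d_2}\times\Z^{d_1}\times T^{-1}\Z^{d_2}\big).
\]
Expansion in Fourier series shows that these packets form a tight frame. Thus
\begin{equation}\label{eq:frame}
\chi_0f_\kappa=c_\lambda\sum_\gamma\langle f_\kappa,\chi_0\Psi_\gamma\rangle\Psi_\gamma,
\end{equation}
with $c_\lambda$ polynomially bounded in $\lambda$. Only those $\gamma$ occur for which $x_0$ and $\nu_0$ are within $O(\lambda^{-1/2})$ of $\supp\chi_0$ and $\supp\beta$. Direct differentiation gives
\[
\big\|(\lambda^{-2}L^{\lambda\nu}-H(\gamma))^M\chi_0\Psi_\gamma^{\lambda\nu}\big\|_2\lesssim(\lambda^{-1/2}\langle\xi_0\rangle)^M .
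\]
If $|H(\gamma)-\bk^2|>\lambda^{\eps-1/2}$, the spectral theorem shows that $\bar m_\kappa(\sqrt{L^{\lambda\nu}})\chi_0\Psi_\gamma^{\lambda\nu}$ has norm $O((\lambda^\eps\langle\xi_0\rangle)^{-M})$. We sum in $u_0$ by Parseval's identity and conclude that these $\gamma$ contribute a negligible $L^2$ function to \eqref{eq:frame}. By (1), we can discard them. The remaining $\gamma$ satisfy the hypotheses of Lemma~\ref{lem:packet}.

\smallskip
(3) \emph{The packets that reach the tube.} We have
\[
\Pi_\kappa\Psi_\gamma=\int\chi(t)e^{it\kappa}V(t/\bk)\Psi_\gamma\,dt,
\]
and $\Psi=V(t/\bk)\Psi_\gamma$ is a packet at $\gamma(t/\bk)$. Write this point as $(x,u,\bk\xi,\bk\nu_1)$. The function $(\chi_\tau b_\kappa)(y',\nu)\Psi^{\kappa\nu}(a,y')$ is $e^{i\kappa(\xi'\cdot y'-\nu\cdot u)}$ times an amplitude. A derivative of this amplitude costs $\lessapprox\lambda\sigma$ in $y'$ and $\lessapprox\lambda\sigma T$ in $\nu$. So the contribution of $\Psi$ to $\|g\|_{\tau,v}$ is negligible, with rapid decay in $u$, unless
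\begin{equation}\label{eq:box}
|x-(a,y'_\tau)|+|\xi'+v'|+|\nu_1-\nu_\tau|\lessapprox\sigma,\qquad|u-v''|\lessapprox\sigma T .
\end{equation}
By (2), we also have $|H(x,\xi,\nu_1)-1|\lessapprox\sigma$.

Let $\Gamma$ be the set of all points $(x,u,\xi,\nu_1)$ with these properties, with $|x|+|\xi|\lesssim1$ and with $\nu_1$ being $T$-admissible. It does not depend on $\kappa$. On $\Gamma$, the vector $\eta'$ is within $\lessapprox\sigma$ of a fixed vector of length $O(c^{1/2})$. This determines $\eta_1$ up to its sign and an error $\lessapprox\sigma$. Hence $\Gamma=\Gamma_+\cup\Gamma_-$, where each part has diameter $\lessapprox\sigma$ in $(x,\xi,\nu)$ and $\lessapprox\sigma T$ in $u$.

\smallskip
(4) \emph{Following the packets back.} The function $\Psi'_\gamma=\bar\beta(\U/\lambda)\chi_0\Psi_\gamma$ is a packet at $\gamma$, and
\[
\langle f_\kappa,\chi_0\Psi_\gamma\rangle=\big\langle f,\ e^{-it_0\sqrt L}\,\bar m_\kappa(\sqrt L)\Psi'_\gamma\big\rangle .
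\]
As a function of $E=L/\lambda$, the multiplier on the right is supported in an interval of length $O(1)$. On this interval the phase $t_0\sqrt{\lambda E}$ has derivative $t_0/(2\bk)+O(T/\lambda)$, and its higher derivatives are $O(T/\lambda)$. So the multiplier equals $\int\mathfrak m(t)V(t)\,dt$, where
\[
|\mathfrak m(t)|\lesssim_M\Big(1+\frac{|t-t_0/(2\bk)|}{1+T/\lambda}\Big)^{-M}.
\]
By Lemma~\ref{lem:packet}, the coefficient is negligible if $f$ vanishes near the base points of $\gamma(t)$ for $|\bk t-t_0/2|\lessapprox1+T/\lambda$. Dividing $(\xi,\nu)$ by $\bk$ does not change the path of the base point and multiplies the time by $\bk$. We may therefore take for $\mathcal R$ the set of points within $\lessapprox\sigma$ in $x$ and $\lessapprox\sigma T$ in $u$ of the base point of some $\gamma(t)$ with
\[
\gamma\in\Gamma,\qquad|t-t_0/2|\lessapprox1+\sigma T .
\]

\smallskip
(5) \emph{The volume of $\mathcal R$.} If $T=1$, the flow has Lipschitz constant $\lessapprox1$ for these times. Then $\mathcal R$ lies within $\lessapprox\sigma$ of two curves of length $\lessapprox1$, and $|\mathcal R|\lessapprox\sigma^{d-1}$.

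If $T>1$, then $|\nu|\sim1$ and we use \eqref{eq:flow}. On each of $\Gamma_\pm$, the angle $\vartheta=2|\nu|t$ ranges over an interval of length $\lessapprox1+\sigma T$, and $|\vartheta|\lessapprox T$. For fixed $\vartheta$, varying $\gamma\in\Gamma_\pm$ changes $x$ by $\lessapprox\sigma$ and $u$ by $\lessapprox\sigma T$. So it suffices to consider one trajectory for each sign. If $\sigma T\le1$, its neighborhood is covered by $\lessapprox1/\sigma$ boxes of volume $\sigma^{d_1}(\sigma T)^{d_2}$. If $\sigma T>1$, then $x$ stays within $\lessapprox\sigma$ of a circle of bounded radius, and $u$ stays in a ball of radius $\lessapprox\sigma T$. In both cases $|\mathcal R|\lessapprox\sigma^{d-1}T^{d_2}$.
\end{proof}

\section{Reduction of Theorem \ref{thm:main} to dyadic spectral multipliers}\label{sec:red}

As in \cite{Ni24}, let $F^{(\iota)}$ be the smooth Littlewood--Paley piece of $F$ with Fourier support in $2^{\iota-1}\le|\tau|\le2^{\iota+1}$. Let $\psi$ be the even cutoff used there, which equals $1$ on $[1/4,4]$ and vanishes unless $1/8\le|\cdot|\le8$.

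We use \cite[Corollary~6.2]{Ni24}, which rests on \cite[Proposition~I.22]{COSY16}. It states that Theorem~\ref{thm:main} holds for $1\le p\le p_*$ provided that, for each such $p$ and each $s>d(1/p-1/2)$ (note that then $s>1/2$), there is $\eps>0$ with
\begin{equation}\label{eq:dyadic}
\|F^{(\iota)}(\sqrt L)\|_{p\to p}\lesssim2^{-\eps\iota}\|F\|_{L^2_s},\qquad\iota\ge0,
\end{equation}
for all even $F$ supported in $1/2\le|\cdot|\le2$. We deduce \eqref{eq:dyadic} from the following estimate, in which $q=q_*$ and $r=p_*'$.

\begin{proposition}\label{prop:reduced}
Let $\lambda\gtrsim1$ be a power of $2$, let $T\ge1$, and assume \eqref{eq:data}. If $\hat F$ is supported in $[\lambda(t_0-1),\lambda(t_0+1)]$, then for every $\eps>0$,
\[
\big\|(F\psi)(\sqrt L/\lambda)\,\beta(\U/\lambda)\big\|_{r\to r}\lesssim_\eps(\lambda T)^\eps\,\lambda^{d/q}\,T^{d_2/q}\,\|F\|_2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
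Let $R=2^{\iota+1}$. On the joint spectrum we have $|\U|\le L$. Hence, on the range of $\psi(\sqrt L)$,
\[
1=\beta_0(R\U)+\sum_{1\lesssim\lambda<R}\beta_1(\lambda\U),
\]
with $\lambda$ running over powers of $2$. Assign $\lambda=R$ to the first term, and put $T=R/\lambda$. The dilation $(x,u)\mapsto(\lambda x,\lambda^2u)$ shows that $(F^{(\iota)}\psi)(\sqrt L)\beta(\lambda\U)$ has the same norm on $L^r$ as $(F^{(\iota)}\psi)(\sqrt L/\lambda)\beta(\U/\lambda)$.

Split $F^{(\iota)}$ into $O(T)$ orthogonal pieces with Fourier supports as in Proposition~\ref{prop:reduced}. By the Cauchy--Schwarz inequality,
\[
\|(F^{(\iota)}\psi)(\sqrt L)\|_{r\to r}\lesssim R^\eps\sum_\lambda\lambda^{d/q}\,T^{d_2/q+1/2}\,\|F^{(\iota)}\|_2\lesssim R^{d/q+2\eps}\|F^{(\iota)}\|_2 .
\]
In the last step we used $1/2\le d_1/q$. By duality, the same bound holds on $L^{p_*}$. On $L^1$ we have the bound $R^{d/2+\eps}\|F^{(\iota)}\|_2$ by \cite{He93}. Interpolation gives
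\[
\|(F^{(\iota)}\psi)(\sqrt L)\|_{p\to p}\lesssim2^{\iota(d(1/p-1/2)+2\eps-s)}\|F\|_{L^2_s},\qquad1\le p\le p_* .
\]
For $p>1$, the operator $(F^{(\iota)}(1-\psi))(\sqrt L)$ has norm $O(2^{-\iota}\|F\|_2)$ by step (2) in the proof of \cite[Proposition~7.1]{Ni24}. This proves \eqref{eq:dyadic} for $p>1$. For $p=1$, \eqref{eq:dyadic} is contained in that proposition.
\end{proof}

\section{Proof of the reduction of Theorem \ref{thm:main}}\label{sec:proof}

We prove Proposition~\ref{prop:reduced}. Let $R=\lambda T$ and $\|F\|_2=1$. Losses of size $R^{C\eps}$ are acceptable, since $\eps$ is arbitrary.

\smallskip
(1) \emph{Localizing the convolution kernel.} Let $\K$ be the convolution kernel of the operator. Choose $\psi_1\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/64,64]$. The kernel $k_1$ of $\psi_1(L)$ is a Schwartz function \cite{Hu84}. The kernel $\K_0$ of $\psi_1(L/\lambda^2)\beta(\U/\lambda)$ is given by
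\[
\K_0^{\lambda\nu}(x)=\beta(\nu)\,\lambda^{d_1}k_1^{\nu/\lambda}(\lambda x).
\]
The $j$-th derivative of $E\mapsto(F\psi)(\sqrt E)$ has $L^2$ norm $O(R^j)$. Hence $\K=\int\mathfrak m(t)V(t)\K_0\,dt$, where $\int|\mathfrak m(t)|\langle t/T\rangle^Mdt\lesssim_MR^C$. Multiplication by $u/T$ corresponds to $iR^{-1}\partial_\nu$. So Lemma~\ref{lem:bounds} gives
\[
\big\|(1+|x|+|u|/T)^M\K\big\|_2\lesssim_MR^C,
\]
with $C$ independent of $M$. Thus $\K$ has $L^1$ norm $O(R^{-M})$ outside the set $\mathcal B=\{|x|\le R^\eps,\ |u|\le R^\eps T\}$.

We have $\|F\|_\infty\lesssim\lambda^{1/2}$, so the norm of the operator on $L^2$ is $O(\lambda^{1/2})$ and $\|\K\|_2\lesssim\lambda^C$. The Cauchy--Schwarz inequality gives $\|\K\|_1\lesssim R^{C\eps}\lambda^CT^{d_2/2}$. By interpolation, the norm on $L^r$ is $O(R^{C\eps}\lambda^CT^{d_2/q})$. This proves the proposition if $\lambda\lesssim R^\eps$.

From now on, $\lambda$ is large and $T\le\lambda^{1/\eps}$. Cover $G$ by left translates of $\mathcal B$ such that the corresponding translates of $\mathcal B\cdot\mathcal B$ have overlap $O(R^{C\eps})$. By left-invariance, we may assume that $f$ is supported in $\mathcal B$ and estimate the output on $\mathcal B\cdot\mathcal B$. At a further cost $R^{C\eps}$, we may restrict $x$ to a ball of radius $c$.

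\smallskip
(2) \emph{Passing to a square function.} Write $F(\xi)=e^{it_0\lambda\xi}F_0(\xi)$, and put
\[
c_\kappa^2=\lambda\int|F_0(\xi)|^2\langle\lambda\xi-\kappa\rangle^{-2}\,d\xi .
\]
Then $\sum c_\kappa^2\lesssim\lambda$. The function $F_0(\cdot/\lambda)$ has Fourier support in $[-1,1]$, so each of its derivatives is $O(c_\kappa)$ on $[\kappa-1,\kappa+1]$. On this interval $|\hat\chi(\xi^2/\kappa-\kappa)|\ge1/2$. A partition of unity therefore gives
\[
(F_0\psi)(\xi/\lambda)=\sum_\kappa c_\kappa\,\hat\chi(\xi^2/\kappa-\kappa)^2\,m_\kappa(\xi),\qquad\xi\ge0,
\]
with $m_\kappa$ as in Section~\ref{sec:tubes}. With $f_\kappa$ as in \eqref{eq:g}, we obtain
\begin{equation}\label{eq:sq}
\big|(F\psi)(\sqrt L/\lambda)\beta(\U/\lambda)f\big|\lesssim\lambda^{1/2}\,\big|(\Pi_\kappa^2f_\kappa)_\kappa\big| .
\end{equation}

\smallskip
(3) \emph{The oscillatory integral.} Decompose $f_\kappa$ by a partition of unity in $x$ into balls of radius $c$. By the last part of Lemma~\ref{lem:kernel}, only $O(1)$ cutoffs $\chi_0$ matter, and their centers are at distance $2+O(c)$ from the output ball. Fix one of them. After a left translation and a change of the orthonormal basis of $\R^{d_1}$, the output region is contained in $\Omega$ and $\chi_0$ is supported in $|x+e_1|\le10c$. The function $f$ is then supported in a ball of radius $\lambda^{C/\eps}$.

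Apply Lemma~\ref{lem:kernel} to both factors of $\Pi_\kappa^2\chi_0f_\kappa$. Up to negligible errors, the intermediate point $y$ satisfies $|y\pm e_1|\le1+O(c)$. Hence $|y|=O(c^{1/2})$, and we may insert a smooth cutoff to this region. With $y=(a,y')$ and $\omega=(y',\nu)$, the function $\Pi_\kappa^2\chi_0f_\kappa(\x)$ becomes
\[
\kappa^{(d_1-1)/2+d_2}\iint e^{i\kappa\phi(\x,\omega)}\,\tilde a_\kappa(x,a,\omega)\,(\Pi_\kappa\chi_0f_\kappa)^{\kappa\nu}(a,y')\,d\omega\,da,
\]
where the amplitudes $\tilde a_\kappa$ are bounded in $C^\infty$. Expand them in a Fourier series in $x$. The coefficients decay rapidly in $C^\infty$ and serve as the functions $b_\kappa$ in \eqref{eq:g}. By Minkowski's inequality,
\[
\big\|(\Pi_\kappa^2\chi_0f_\kappa)_\kappa\big\|_{L^r(\Omega)}\lesssim\lambda^{(d-1)/2}\sup\|\T g\|_{L^r(\Omega)},
\]
up to a negligible error. The supremum is over $a=O(c^{1/2})$ and over $(b_\kappa)$ in a bounded subset of $C^\infty$.

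\smallskip
(4) \emph{Conclusion.} In Propositions~\ref{prop:osc} and~\ref{prop:tubes} the powers of $\sigma$ cancel, so
\[
\|\T g\|_{L^r(\Omega)}\lessapprox\lambda^{-d/r}\,T^{d_2/q}\,\|f\|_r .
\]
The negligible errors are covered by this bound, because $\|f\|_2\le\lambda^{C/\eps}\|f\|_r$. Together with \eqref{eq:sq}, we arrive at the constant
\[
R^{C\eps}\,\lambda^{1/2+(d-1)/2-d/r}\,T^{d_2/q}=R^{C\eps}\,\lambda^{d/q}\,T^{d_2/q}.
\]
This proves Proposition~\ref{prop:reduced}. \qed

\section{Failure of the Euclidean range}\label{sec:counter}

We prove Theorem~\ref{thm:lower}. Now $1\le p<2$ is arbitrary and $1/q=1/p-1/2$. Let $\lambda$ be large and $\sigma=\lambda^{-1/3}$. Choose a Schwartz function $h\neq0$ on $G$ with $h^\mu=0$ for $|\mu|>c/40$, and put
\[
f=e^{i\lambda x_1}h_\sigma,\qquad h_\sigma(x,u)=h(x_1/\sigma,\,x'/\sigma^2,\,u/\sigma^3).
\]
Then $\beta_0(\U/\lambda)f=f$, and $\|f\|_p^p\sim\|f\|_2^2\sim\|f\|_1\sim\mathsf V:=\sigma^{2d_1-1+3d_2}$.

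Since $X_1=\partial_{x_1}+\frac12[(0,x'),e_1]\cdot\nabla_u$, applying $X_1$ to $h_\sigma$ costs a factor $\sigma^{-1}$. Each of the other fields $X_j$ costs $\sigma^{-2}$. Therefore
\[
\|(L-\lambda^2)f\|_2=\|Lh_\sigma-2i\lambda X_1h_\sigma\|_2\lesssim\lambda\sigma^{-1}\|f\|_2 .
\]
So at least half of the spectral measure of $f$ with respect to $\sqrt L$ lies within $O(1/\sigma)$ of $\lambda$. By the pigeonhole principle, some interval $[\kappa-1,\kappa+1]$ with $|\kappa-\lambda|\lesssim1/\sigma$ carries a proportion $\gtrsim\sigma$ of it. For this $\kappa$,
\begin{equation}\label{eq:low2}
\|\Pi_\kappa f\|_2^2\gtrsim\sigma\mathsf V .
\end{equation}

By Lemma~\ref{lem:kernel}, the convolution kernel of $\Pi_\kappa\beta_0(\U/\lambda)$ is, up to a bounded error, a constant multiple of
\[
\kappa^{(d_1-1)/2+d_2}\int e^{i\kappa(\nu\cdot u+\varphi(x,0,\nu))}\,a_\kappa(x,\nu)\,\beta_0(\kappa\nu/\lambda)\,d\nu .
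\]
The Hessian of the phase in $\nu$ is $-|x|^3I/12+O(c^2)$, and $|x|\sim1$. By stationary phase, the kernel is $O(\lambda^{(d-1)/2})$. Hence
\begin{equation}\label{eq:upinf}
\|\Pi_\kappa f\|_\infty\lesssim\lambda^{(d-1)/2}\,\mathsf V=\sigma^{(d_1+1+3d_2)/2}.
\end{equation}
Insert \eqref{eq:low2} and \eqref{eq:upinf} into $\|\Pi_\kappa f\|_2^2\le\|\Pi_\kappa f\|_p^p\,\|\Pi_\kappa f\|_\infty^{2-p}$. This gives
\begin{equation}\label{eq:lower}
\|\Pi_\kappa\|_{p\to p}\gtrsim\sigma^{1/p-(d_1+1+3d_2)/q}\sim\kappa^{(d_1+3d_2)/(3q)-1/6}.
\end{equation}

By dilation, $\Pi_\kappa$ has the same norm as $F_\kappa(L)$, where $F_\kappa(E)=\hat\chi(\kappa(E-1))$. We have $\|F_\kappa\|_{L^2_{s,\sloc}}\lesssim\kappa^{s-1/2}$. Letting $\lambda\to\infty$ in \eqref{eq:lower} proves the first assertion.

For the second, note that $\chi$ is supported away from the origin. So the Weyl fractional derivative of order $\delta+1$ of $\hat\chi$ is a Schwartz function. Thus there is a Schwartz function $\varrho$ with
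\[
F_\kappa(E)=\kappa^{\delta+1}\int\varrho(\kappa(t-1))\,(t-E)_+^\delta\,dt .
\]
If $(1-L)_+^\delta$ is bounded on $L^p$, then $\|(t-L)_+^\delta\|_{p\to p}\lesssim t^\delta$ for $t>0$, by dilation. It follows that $\|F_\kappa(L)\|_{p\to p}\lesssim\kappa^\delta$. Comparison with \eqref{eq:lower} completes the proof. \qed

\begin{thebibliography}{MNSS26}

\bibitem[Be17]{Be17} I.~Bejenaru, \emph{The multilinear restriction estimate: a short proof and a refinement}, Math. Res. Lett. 24 (2017).

\bibitem[BCT06]{BCT06} J.~Bennett, A.~Carbery, T.~Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006).

\bibitem[BD15]{BD15} J.~Bourgain, C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem[BG11]{BG11} J.~Bourgain, L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011).

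\bibitem[COSY16]{COSY16} P.~Chen, E.~M.~Ouhabaz, A.~Sikora, L.~Yan, \emph{Restriction estimates, sharp spectral multipliers and endpoint estimates for Bochner--Riesz means}, J. Anal. Math. 129 (2016).

\bibitem[Ch91]{Ch91} M.~Christ, \emph{$L^p$ bounds for spectral multipliers on nilpotent groups}, Trans. Amer. Math. Soc. 328 (1991).

\bibitem[Fe73]{Fe73} C.~Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. 15 (1973).

\bibitem[Fo89]{Fo89} G.~B.~Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem[Gu15]{Gu15} L.~Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015).

\bibitem[Gu18]{Gu18} L.~Guth, \emph{Restriction estimates using polynomial partitioning II}, Acta Math. 221 (2018).

\bibitem[He93]{He93} W.~Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993).

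\bibitem[Hu84]{Hu84} A.~Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984).

\bibitem[Le18]{Le18} S.~Lee, \emph{Square function estimates for the Bochner--Riesz means}, Anal. PDE 11 (2018).

\bibitem[MMN23]{MMN23} A.~Martini, D.~Müller, S.~Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[MM90]{MM90} G.~Mauceri, S.~Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoam. 6 (1990).

\bibitem[MNSS26]{MNSS26} D.~Müller, L.~Niedorf, A.~Seeger, B.~Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

\bibitem[MS15]{MS15} D.~Müller, A.~Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE 8 (2015).

\bibitem[MS94]{MS94} D.~Müller, E.~M.~Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994).

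\bibitem[Ni24]{Ni24} L.~Niedorf, \emph{An $L^p$-spectral multiplier theorem with sharp $p$-specific regularity bound on Heisenberg type groups}, J. Fourier Anal. Appl. 30 (2024), arXiv:2203.01307.

\bibitem[Ni25]{Ni25} L.~Niedorf, \emph{Spectral multipliers on Métivier groups}, Studia Math. (2025), arXiv:2412.07920.

\bibitem[Si26]{Si26} J.~Singh, \emph{Stein's square function associated with the Bochner--Riesz means on Métivier groups and its applications}, arXiv:2604.27931.

\bibitem[St93]{St93} E.~M.~Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
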